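\documentclass[]{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage{hyperref}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\Acal}{\mathcal{A}}
\newcommand*{\Lcal}{\mathcal{L}}
\newcommand*{\Ocal}{\mathcal{O}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\newcommand{\dee}{\mathop{}\!\mathrm{d}}
\newcommand*{\e}{\mathrm{e}}
\newcommand*{\ii}{\mathrm{i}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\title[The inviscid modified Leray-$\alpha$ model blows up]{The inviscid modified Leray-$\alpha$ model blows up from smooth data in two and three dimensions}
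\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modified Leray-$\alpha$ model, finite-time blow-up, wave breaking, inviscid regularization}
\subjclass[2020]{35Q35, 35B44, 76B03}

\begin{document}

\begin{abstract}
The inviscid modified Leray-$\alpha$ model is obtained by filtering one factor in the nonlinearity of the Euler equations, and it conserves the $H^1$ norm of the velocity.
This suggests that its solutions should be at least as regular as those of the Euler equations, which in the plane are smooth for all times.
We prove that the opposite is true: for every $\alpha>0$, in two and three dimensions, there are smooth periodic initial data for which the vorticity becomes infinite in finite time, without any forcing.
In two dimensions such data are dense in $C^1$, and they accumulate in $C^\infty$ at every analytic steady flow.
\end{abstract}

\maketitle

\section{Introduction}
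The inviscid modified Leray-$\alpha$ model
\begin{equation}\label{eq:ML}
  v_t + (v\cdot\nabla)u + \nabla P = 0, \qquad v = u-\alpha^2\Delta u, \qquad \nabla\cdot u = 0,
\end{equation}
where $\alpha>0$ is the width of a filter, originates in the subgrid scale model of turbulence proposed in \cite{IlyLunTit2006}.
It belongs to the family of $\alpha$-models, along with the Euler-$\alpha$ equations \cite{HolMarRat1998} and the Leray-$\alpha$ \cite{CheHolOlsTit2005}, Clark-$\alpha$ \cite{CaoHolTit2005}, and simplified Bardina \cite{CaoLunTit2006} models.
Without viscosity, all of them reduce to the incompressible Euler equations for $\alpha=0$.
As is customary, we consider periodic velocities with zero mean.

Multiplying \eqref{eq:ML} by $u$ shows that smooth solutions conserve the energy
\begin{equation}\label{eq:energy}
  \int \left(\abs{u}^2 + \alpha^2\abs{\nabla u}^2\right)(t,x) \dee x,
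\end{equation}
which controls one derivative more than the kinetic energy of an ideal fluid.
When viscosity is added, this leads to global well-posedness in three dimensions, see \cite{IlyLunTit2006}, while the convergence to the two-dimensional Navier--Stokes equations as $\alpha\to0$ is quantified in \cite{CaoTit2009}.

The inviscid $\alpha$-models are commonly regarded as regularizations of the Euler equations, cf.\ \cite{BouTit2023}, where one finds conditions under which weak solutions of \eqref{eq:ML} conserve \eqref{eq:energy}.
For some members of the family this view is supported by global regularity theorems.
Examples are the simplified Bardina model in three dimensions \cite{CaoLunTit2006} and the Euler-$\alpha$ equations in two dimensions \cite{OliShk2001}.
On the other hand, the Camassa--Holm equation conserves the one-dimensional version of \eqref{eq:energy}, and yet its waves can break \cite{ConEsc1998}.
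To the best of our knowledge, it has remained open, both in two and in three dimensions, whether smooth solutions of \eqref{eq:ML} stay smooth.

Our main result is that they do not.
We construct smooth solutions on the two-dimensional torus which remain bounded in $W^{1,r}$ for every $r<\infty$, while the vorticity at a fixed point tends to infinity in finite time.
These also solve the three-dimensional equations.
Thus in the plane the filter creates singularities which the Euler equations do not have.
Moreover, such solutions are abundant.
By Theorem~\ref{thm:steady}, their initial data can be taken arbitrarily close in $C^\infty$ to any analytic steady flow.
By Theorem~\ref{thm:dense}, \emph{every} smooth planar datum admits a smooth perturbation of size $\delta$ in $C^1$ for which the lifespan is at most $64/\delta$.

The singularity is built from infinitely many thin shear layers, each of which is amplified by its predecessor.
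This type of cascade is due to C\'ordoba and Mart\'inez-Zoroa, who used it for the forced Euler and porous media equations \cite{CorMar2023,CorMar2024}.
Recent preprints obtain blow-up from smooth data without forcing, for the three-dimensional Euler equations \cite{OpenAI2026,Zheng2026Euler,AlpBucCoi2026} and for the porous media equation \cite{Zheng2026IPM,Dai2026}.
As in \cite{OpenAI2026,Zheng2026Euler}, we construct a sequence of exact solutions whose initial data converge and whose gradients become unbounded.
None of these works treats \eqref{eq:ML}, and our proofs do not rely on their results.

Indeed, short waves behave differently for \eqref{eq:ML}.
To leading order they are not transported by the flow.
Furthermore, the nonlinearity is of order zero in $\nabla u$, so that a short wavelength alone does not weaken the interaction of a wave packet with itself.
We obtain the required smallness from the aspect ratio of the layers instead, and exploit it in analytic norms with a shrinking radius, a device found in, e.g., \cite{LevOli1997}.
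The second ingredient is an identity, special to two dimensions, by which no linear perturbation can grow faster than a well-placed layer.
Together they reduce each step of the cascade to a single energy estimate.

The paper proceeds as follows.
Section~\ref{s:smooth} collects the basic properties of smooth solutions and introduces the layers.
In Section~\ref{s:layer} we determine how one layer evolves on a given background.
Section~\ref{s:steady} iterates this step and proves blow-up close to steady flows, and Section~\ref{s:dense} carries the result over to arbitrary flows.

\section{Smooth solutions of the modified Leray-\texorpdfstring{$\alpha$}{alpha} model}\label{s:smooth}
We work on $\T^2=\R^2/2\pi\Z^2$ with the Lebesgue measure normalized to one.
By a \emph{field} we mean a smooth, real, divergence-free vector field with zero mean, and frequencies range over $\Z^2\setminus\{0\}$.
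We write $k^\perp=(-k_2,k_1)$, $k\wedge q=k^\perp\cdot q$, and $\curl u=\partial_1u_2-\partial_2u_1$.
The parameter $\alpha$ is fixed, and $C$, $c$, as well as the constants implicit in $\Ocal(\cdot)$, are positive and depend only on $\alpha$.

\subsection{Properties of smooth solutions}
Let $\Lambda=(1-\alpha^2\Delta)^{1/2}$, whose symbol $\Lambda(k)$ is comparable to $\abs{k}$.
Let $\Pi$ be the Leray projection, whose symbol $\Pi_k$ is the orthogonal projection onto $\R k^\perp$.
Then \eqref{eq:ML} reads
\begin{equation}\label{eq:ode}
  u_t = B(u,u), \qquad B(f,g) = -\Lambda^{-2}\Pi\left((\Lambda^2f\cdot\nabla)g\right).
\end{equation}
The Fourier coefficient of $B(f,g)$ at $k$ is the sum over $p+q=k$ of the terms
\begin{equation}\label{eq:b}
  b_{p,q}(f,g) = -\ii\,\frac{\Lambda(p)^2}{\Lambda(k)^2}\,\bigl(\hat f(p)\cdot q\bigr)\,\Pi_k\hat g(q).
\end{equation}
As $\hat f(p)$ is a multiple of $p^\perp$, we have $\abs{\hat f(p)\cdot q}=\abs{\hat f(p)}\abs{k\wedge q}/\abs{p}$, and therefore
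\begin{equation}\label{eq:bbound}
  \Lambda(k)\abs{b_{p,q}(f,g)} \le C\,\frac{\abs{k\wedge q}}{\abs{k}\abs{q}}\,\abs{\widehat{\Lambda f}(p)}\,\abs{\widehat{\Lambda g}(q)}, \qquad k=p+q.
\end{equation}
The fraction is at most one. Hence $B$ is bounded with respect to the norm
\begin{equation*}
  \norm{f}_\Acal = \sum_k\abs{k}\abs{\hat f(k)}.
\end{equation*}
This norm dominates the supremum norms of $f$, $\nabla f$, and $\curl f$, and it satisfies $\norm{f}_\Acal\le C\norm{f}_{H^3}$.

\begin{prp}\label{prp:local}
  Every field $u_0$ is the initial datum of a unique smooth solution $u$ of \eqref{eq:ode}, defined on a maximal interval $[0,T^*)$. It has the following properties.
  \begin{enumerate}[label=\textup{(\roman*)}]
    \item If $T<T^*$ and a sequence of fields converges to $u_0$ in $H^3$, then the corresponding solutions eventually exist on $[0,T]$ and converge to $u$ in $C([0,T];H^3)$.
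    \item If $T^*<\infty$, then $\int_0^{T^*}\norm{\nabla u}_{L^\infty}\dee t=\infty$ and $\norm{u(t)}_\Acal\ge c/(T^*-t)$.
    \item If $u_0$ is a trigonometric polynomial and $T<T^*$, then there is $\eta>0$ such that $\sum_k\abs{k}\e^{\eta\abs{k}}\abs{\hat u(t,k)}$ is bounded on $[0,T]$.
  \end{enumerate}
\end{prp}

\begin{proof}
  Summing over repeated indices and using $\nabla\cdot f=0$, we have
  \begin{equation}\label{eq:div}
    (\Lambda^2f\cdot\nabla)g = \partial_j(f_jg) - \alpha^2\partial_l(\partial_lf_j\,\partial_jg) + \alpha^2\partial_j(\partial_lf_j\,\partial_lg).
  \end{equation}
  The product estimate $\norm{\phi\psi}_{H^{s-1}}\le C_s(\norm{\phi}_{L^\infty}\norm{\psi}_{H^{s-1}}+\norm{\phi}_{H^{s-1}}\norm{\psi}_{L^\infty})$ thus gives
  \begin{equation}\label{eq:tame}
    \norm{B(f,g)}_{H^s} \le C_s\left(\norm{\nabla f}_{L^\infty}\norm{g}_{H^s}+\norm{f}_{H^s}\norm{\nabla g}_{L^\infty}\right)
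  \end{equation}
  for all integers $s\ge3$.
  Consequently, \eqref{eq:ode} is an ordinary differential equation in $H^s$ with a locally Lipschitz right-hand side, which yields existence, uniqueness, and (i).
  By \eqref{eq:tame} and Gronwall's inequality, every $H^s$ norm stays bounded as long as $\int\norm{\nabla u}_{L^\infty}\dee t$ does.
  Hence $T^*$ is independent of $s$, and the first claim in (ii) holds.
  The second one then follows from $\norm{u_t}_\Acal\le C\norm{u}_\Acal^2$.

  For (iii), let $J\ge1$ and $\theta(k)=\e^{\eta\min\{\abs{k},J\}}-1$, so that $\theta(p+q)\le\theta(p)+\theta(q)+\theta(p)\theta(q)$.
  By \eqref{eq:bbound}, the continuous function $h(t)=\sum_k\theta(k)\abs{k}\abs{\hat u(t,k)}$ satisfies
  \begin{equation*}
    h(t)\le h(0)+C\int_0^t\left(\norm{u}_\Acal h+h^2\right)\dee t'.
  \end{equation*}
  Since $h(0)\to0$ as $\eta\to0$, uniformly in $J$, there is $\eta>0$ for which $h\le1$ on $[0,T]$ for all $J$. It remains to let $J\to\infty$.
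\end{proof}

\begin{rem}\label{rem:3d}
  The estimate \eqref{eq:tame} also holds on $\T^3$, so smooth solutions are unique there as well.
  If $u$ is a solution on $\T^2$, then $(u_1,u_2,0)$ is a solution on $\T^3$ which does not depend on $x_3$.
  Every blow-up constructed below is therefore also a blow-up for the three-dimensional model.
\end{rem}

\subsection{The strain}
For a field $u$, let $S[u]$ be the symmetric part of $\nabla u$. Given a unit vector $\tau$, we introduce
\begin{equation*}
  \sigma_\tau[u] = -\tau\cdot S[u](0)\tau \qquad\text{and}\qquad \gamma[u]=\max_{x\in\T^2}\abs{S[u](x)}_{\mathrm{op}},
\end{equation*}
where $\abs{\cdot}_{\mathrm{op}}$ is the operator norm.
Thus $\sigma_\tau$ is the rate of compression at the origin in the direction $\tau$, while $\gamma$ is the largest rate of compression anywhere.
Note that $\sigma_\tau$ is linear and $\gamma$ is a seminorm. Since $S[u]$ is traceless,
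\begin{equation}\label{eq:strain}
  \sigma_{\tau^\perp}[u]=-\sigma_\tau[u], \qquad \abs{\sigma_\tau[u]}\le\gamma[u]\le\norm{u}_\Acal.
\end{equation}
We denote the linearization of \eqref{eq:ode} and the inner product belonging to \eqref{eq:energy} by
\begin{equation*}
  \Lcal_uw=B(u,w)+B(w,u), \qquad (f,g)_E=\int_{\T^2}\Lambda f\cdot\Lambda g\dee x.
\end{equation*}
It will be essential that no constant appears in front of $\gamma$ in the following estimate.

\begin{prp}\label{prp:sharp}
  All fields $u$ and $w$ satisfy
  \begin{equation*}
    (\Lcal_uw,w)_E = -\int_{\T^2}\left(w\cdot S[u]w+\alpha^2\,\partial_lw\cdot S[u]\partial_lw\right)\dee x \le \gamma[u]\,(w,w)_E.
  \end{equation*}
\end{prp}

\begin{proof}
  We have $(B(u,w),w)_E=0$, because $\Lambda^2u$ is divergence-free.
  By \eqref{eq:div} and an integration by parts,
  \begin{equation*}
    (B(w,u),w)_E = -\int_{\T^2}\left(w_iw_j\,\partial_ju_i+\alpha^2\,\partial_lw_i\,\partial_lw_j\,\partial_ju_i-\alpha^2\,\partial_jw_i\,\partial_lw_j\,\partial_lu_i\right)\dee x.
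  \end{equation*}
  The square of a traceless $2\times2$ matrix is a multiple of the identity, so $\partial_jw_i\,\partial_lw_j=-\det(\nabla w)\delta_{il}$.
  The last term is therefore a multiple of $\nabla\cdot u$, and vanishes.
\end{proof}

\subsection{Shear layers}
The choice of building blocks is explained by a formal argument.
Suppose that we add to a solution $u$ a very short wave, located at the origin, whose velocity is parallel to $\tau$.
The wave is much larger in $v$ than in $u$, so its leading contribution to \eqref{eq:ML} is through the factor $v$.
The component of the equation in the direction $\tau$ then suggests that its amplitude $a$ obeys
\begin{equation}\label{eq:formal}
  a'=\sigma_\tau[u]\,a.
\end{equation}
In turn, the wave compresses the fluid at the rate $a/2$ in a direction which makes the angle $\pi/4$ with $\tau$, and can therefore amplify a still shorter wave.

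To make this precise, let $\tau$ be a unit vector, let $L\ge10$, and set
\begin{equation*}
  \xi(k)=\left(\frac{k\cdot\tau}{L},\frac{k\cdot\tau^\perp}{L^4}\right), \qquad\text{so that}\qquad \frac{\abs{k}}{L^4}\le\abs{\xi(k)}\le\frac{\abs{k}}{L}.
\end{equation*}
The function $\chi(\xi)=\max\{0,\,1-\abs{\xi-(0,2)},\,1-\abs{\xi+(0,2)}\}$ is even and Lipschitz continuous.
On its support one has $\abs{\xi_1}\le1\le\abs{\xi_2}$ and $\abs{\xi}\le3$.

\begin{dfn}\label{def:layer}
  The \emph{layer} with direction $\tau$ and scale $L$ is the field
  \begin{equation*}
    W(x)=\frac1Z\sum_k\chi(\xi(k))\,\frac{k^\perp}{\abs{k}^2}\,\sin(k\cdot x), \qquad Z=\sum_k\chi(\xi(k)).
  \end{equation*}
\end{dfn}

This is a trigonometric polynomial, concentrated in a region of length $L^{-1}$ and thickness $L^{-4}$ around the origin.
The map $\xi$ has Jacobian $L^{-5}$ and varies by at most $\sqrt2/L$ over a unit square.
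Comparing sums with integrals, we find that $cL^5\le Z\le CL^5$, and that at most $CL^5$ frequencies satisfy $\abs{\xi(k)}\le4$, uniformly in $\tau$.
Hence $\hat W(k)=-\ii\chi(\xi(k))k^\perp/(Z\abs{k}^2)$ obeys
\begin{equation}\label{eq:What}
  \abs{\hat W(k)}\le CL^{-9}, \qquad \abs{\hat W(k+q)-\hat W(k)}\le CL^{-10}\abs{q}.
\end{equation}
Furthermore, $S[W](x)$ is a convex combination of the matrices
\begin{equation*}
  \frac{k^\perp\otimes k+k\otimes k^\perp}{2\abs{k}^2}\cos(k\cdot x), \qquad\text{where}\quad \frac{k}{\abs{k}}=\pm\tau^\perp+\Ocal(L^{-3}).
\end{equation*}
With the notation $\tau'=(\tau+\tau^\perp)/\sqrt2$, we conclude that
\begin{equation}\label{eq:Wprop}
  \norm{W}_\Acal=\curl W(0)=1, \qquad \gamma[W]\le\frac12, \qquad \sigma_{\tau'}[W]=\frac12+\Ocal(L^{-3}).
\end{equation}

\section{Shear layers on a smooth background}\label{s:layer}
The aim of this section is to justify \eqref{eq:formal} for the full nonlinear equation, including amplification factors which exceed any fixed power of $L$.

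\subsection{Norms adapted to a layer}
Let $\tau$, $L$, and $W$ be as in Definition~\ref{def:layer}. For $1\le\rho\le2$ and an auxiliary number $J\ge L$, we set
\begin{equation*}
  \jb{k}=1+\abs{\xi(k)}, \qquad m(k)=\min\{\jb{k},J\}, \qquad \mu(k)=\jb{k}^2\e^{\rho m(k)}.
\end{equation*}
Writing $\mu$ and $m$ also for the associated Fourier multipliers, we define
\begin{equation*}
  (f,g)_\rho=L^5(\mu f,\mu g)_E, \qquad \norm{f}_\rho^2=(f,f)_\rho, \qquad [f]_\rho=\norm{m^{1/2}f}_\rho.
\end{equation*}
The truncation at $J$ only serves to make these norms finite for all fields. No constant below depends on $J$, $\rho$, $L$, or $\tau$.

Since $m$ is subadditive and $\abs{\log\mu(k+q)-\log\mu(k)}\le4\abs{q}/L$, we have
\begin{subequations}
\begin{align}
  \mu(p+q)&\le2\left(\jb{p}^{-2}+\jb{q}^{-2}\right)\mu(p)\mu(q), \label{eq:mu:prod}\\
  \abs{\mu(k+q)-\mu(k)}&\le4L^{-1}\abs{q}\,\e^{4\abs{q}/L}\mu(k). \label{eq:mu:diff}
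\end{align}
\end{subequations}
Another comparison with an integral gives
\begin{equation}\label{eq:count}
  \sum_k\jb{k}^{-4}\le CL^5.
\end{equation}
From the definitions, the Cauchy--Schwarz inequality, and \eqref{eq:What}, it then follows that
\begin{equation}\label{eq:embed}
  \sum_k\abs{k}\e^{m(k)}\abs{\hat f(k)}\le C\norm{f}_\rho, \qquad \norm{\nabla f}_{L^2}\le CL^{-5/2}\norm{f}_\rho, \qquad \norm{W}_\rho\le[W]_\rho\le C.
\end{equation}
In these norms the nonlinearity is small, at the expense of one power of $m$.

\begin{lem}\label{lem:nonlin}
  All fields $f$, $g$, and $h$ satisfy
  \begin{equation*}
    \abs{(B(f,g),h)_\rho}\le CL^{-1/2}\norm{f}_\rho[g]_\rho[h]_\rho.
  \end{equation*}
\end{lem}

\begin{proof}
  Let $F(k)=\mu(k)\abs{\widehat{\Lambda f}(k)}$, so that $\norm{f}_\rho=L^{5/2}\norm{F}_{2}$, where $\norm{\cdot}_2$ is the norm of square-summable sequences. Define $G$ and $H$ likewise.
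  By \eqref{eq:bbound} and \eqref{eq:mu:prod},
  \begin{equation}\label{eq:tri}
    \abs{(B(f,g),h)_\rho}\le CL^5\sum_{p+q=k}\frac{\abs{k\wedge q}}{\abs{k}\abs{q}}\left(\jb{p}^{-2}+\jb{q}^{-2}\right)F(p)G(q)H(k).
  \end{equation}
  We split the sum in two parts. In each we apply Young's inequality, with one summable and two square-summable factors.

  \textit{(i) $\abs{q}\le L^2$ or $\abs{k}\le L^2$}:
  The disc of radius $L^2$ contains at most $CL^4$ frequencies.
  The sum of $G$ over this disc is thus at most $CL^2\norm{G}_2$, and similarly for $H$.
  Hence these terms add up to at most $CL^2\norm{F}_2\norm{G}_2\norm{H}_2$.

  \textit{(ii) $\abs{q}>L^2$ and $\abs{k}>L^2$}:
  Here $\abs{k\cdot\tau}/\abs{k}\le\min\{1,\jb{k}/L\}\le(m(k)/L)^{1/2}$, where we have used $J\ge L$, and the same holds for $q$. Therefore
  \begin{equation*}
    \frac{\abs{k\wedge q}}{\abs{k}\abs{q}}\le\frac{\abs{k\cdot\tau}}{\abs{k}}+\frac{\abs{q\cdot\tau}}{\abs{q}}\le2L^{-1/2}m(q)^{1/2}m(k)^{1/2}.
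  \end{equation*}
  The factor which carries the weight $\jb{\cdot}^{-2}$ is summable by \eqref{eq:count}, at the cost of $CL^{5/2}$.
  Hence these terms add up to at most $CL^2\norm{F}_2\norm{m^{1/2}G}_2\norm{m^{1/2}H}_2$.

  As $m\ge1$, the right-hand side of \eqref{eq:tri} is at most $CL^{5+2-15/2}\norm{f}_\rho[g]_\rho[h]_\rho$.
\end{proof}

Next we show that Proposition~\ref{prp:sharp} survives in the weighted norms, and that $W$ is almost an eigenfunction of $\Lcal_u$.

\begin{lem}\label{lem:lin}
  Let $u$ be a field with $K=\sum_q\abs{q}^2\e^{4\abs{q}/L}\abs{\hat u(q)}<\infty$. Then, for every field $z$,
  \begin{subequations}
  \begin{align}
    (\Lcal_uz,z)_\rho&\le\left(\gamma[u]+CKL^{-1}\right)\norm{z}_\rho^2, \label{eq:lin:a}\\
    \norm{\Lcal_uW-\sigma_\tau[u]W}_\rho&\le CKL^{-1}. \label{eq:lin:b}
  \end{align}
  \end{subequations}
\end{lem}

\begin{proof}
  The Fourier coefficient at $k$ of the commutator $Y=\mu\Lcal_uz-\Lcal_u\mu z$ equals
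  \begin{equation*}
    \sum_{p+q=k}\bigl(\mu(p+q)-\mu(p)\bigr)\bigl(b_{q,p}(u,z)+b_{p,q}(z,u)\bigr).
  \end{equation*}
  By \eqref{eq:bbound}, \eqref{eq:mu:diff}, and Young's inequality, $\norm{\Lambda Y}_{L^2}\le CKL^{-1}\norm{\Lambda\mu z}_{L^2}$.
  Applying Proposition~\ref{prp:sharp} to the field $w=\mu z$, we obtain \eqref{eq:lin:a}.

  The expression inside the norm in \eqref{eq:lin:b} is linear in $u$.
  Extending the norm to complex-valued functions, it therefore suffices to consider a single mode $u=\beta\e^{\ii q\cdot x}$ with $\beta\cdot q=0$ and $\abs{\beta}=1$, and to show that
  \begin{equation}\label{eq:mode}
    \norm{\Lcal_uW-\sigma W}_\rho\le CL^{-1}\abs{q}^2\e^{4\abs{q}/L}, \qquad \sigma=-\ii(q\cdot\tau)(\beta\cdot\tau).
  \end{equation}

  \textit{(i) $\abs{q}>L$}:
  By \eqref{eq:bbound}, \eqref{eq:embed}, and $\mu(k+q)\le\e^{4\abs{q}/L}\mu(k)$, both $\norm{\Lcal_uW}_\rho$ and $\norm{\sigma W}_\rho$ are at most $C\abs{q}\e^{4\abs{q}/L}$, which implies \eqref{eq:mode}.

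  \textit{(ii) $\abs{q}\le L$}:
  Let $\hat W(k)\neq0$. Then $k$ and $k+q$ have length comparable to $L^4$, and their components along $\tau$ are at most $2L$.
  Consequently, $\Pi_k$ and $\Pi_{k+q}$ both equal $\tau\otimes\tau+\Ocal(L^{-3})$, and $\Lambda(k)/\Lambda(k+q)=1+\Ocal(L^{-3})$.
  Since $\hat W(k)=\Pi_k\hat W(k)$, we deduce from \eqref{eq:b} and \eqref{eq:What} that
  \begin{equation*}
    b_{k,q}(W,u)=\sigma\hat W(k)+\Ocal(L^{-12}\abs{q}), \qquad b_{q,k}(u,W)=\Ocal(L^{-13}\abs{q}^2).
  \end{equation*}
  Both terms vanish if $\hat W(k)=0$.
  In either case, the second estimate in \eqref{eq:What} shows that the Fourier coefficient of $\Lcal_uW-\sigma W$ at $k+q$ is $\Ocal(L^{-10}\abs{q}^2)$.
  It can be nonzero only if $\abs{\xi(k+q)}\le4$.
  There are at most $CL^5$ such frequencies, and for them $\mu\le C$ and $\Lambda\le CL^4$.
  The left-hand side of \eqref{eq:mode} is thus at most $CL^{5/2}\cdot L^{5/2}\cdot L^4\cdot L^{-10}\abs{q}^2=CL^{-1}\abs{q}^2$.
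\end{proof}

\subsection{Evolution of a layer}
We describe the size and the analyticity of the background by a single number.

\begin{dfn}
  A smooth solution $u$ on $[0,T]$ has \emph{level} $\ell>0$ if $T\le\e^\ell$ and
  \begin{equation*}
    \sum_k\abs{k}^2\exp\bigl(\e^{-\ell}\abs{k}\bigr)\abs{\hat u(t,k)}\le\e^\ell \quad\text{for } 0\le t\le T.
  \end{equation*}
\end{dfn}

A solution of level $\ell$ also has every higher level, and it satisfies $\gamma[u(t)]\le\e^\ell$.
Moreover, we write
\begin{equation*}
  \Gamma(u,t)=\int_0^t\gamma[u(t')]\dee t', \qquad \Sigma_\tau(u,t)=\int_0^t\sigma_\tau[u(t')]\dee t'.
\end{equation*}
By \eqref{eq:strain}, $\abs{\Sigma_\tau}\le\Gamma$, and $\Gamma-\Sigma_\tau$ is nondecreasing in $t$.
This difference measures how much faster than the layer an error can grow.
From now on, $\ell_0$ denotes a constant, depending only on $\alpha$, which is so large that the finitely many inequalities between functions of $\ell$ used below hold for all $\ell\ge\ell_0$.

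\begin{prp}\label{prp:layer}
  Let $u$ be a solution on $[0,T]$ of level $\ell\ge\ell_0$, let $\tau$ be a unit vector, and let $\varepsilon\in\R\setminus\{0\}$. Set
  \begin{equation*}
    a(t)=\varepsilon\exp\Sigma_\tau(u,t), \qquad I(t)=\int_0^t\abs{a(t')}\dee t',
  \end{equation*}
  and assume that
  \begin{equation}\label{eq:hyp}
    \Gamma(u,T)-\Sigma_\tau(u,T)\le\ell \qquad\text{and}\qquad \max_{[0,T]}\abs{a}\le\e^{2\ell}.
  \end{equation}
  Let $W$ be the layer with direction $\tau$ and scale $L=\e^{\ell^2}$.
  Then the solution $u_\varepsilon$ with initial datum $u(0)+\varepsilon W$ exists on $[0,T]$ and has level $\ell^4$.
  For $0\le t\le T$ it satisfies
  \begin{equation}\label{eq:close}
    \norm{u_\varepsilon-u-aW}_\Acal\le\e^{-3\ell}, \qquad \norm{\nabla(u_\varepsilon-u)}_{L^2}\le\e^{-2\ell^2},
  \end{equation}
  as well as
  \begin{subequations}\label{eq:new}
  \begin{gather}
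    \Gamma(u_\varepsilon,t)\le\Gamma(u,t)+\tfrac12I(t)+1, \label{eq:new:Gamma}\\
    \bigl\lvert\Sigma_{\tau'}(u_\varepsilon,t)-\Sigma_{\tau'}(u,t)-\tfrac12\sgn(\varepsilon)I(t)\bigr\rvert\le1. \label{eq:new:Sigma}
  \end{gather}
  \end{subequations}
\end{prp}

\begin{proof}
  We abbreviate $\sigma=\sigma_\tau[u(t)]$ and $\gamma=\gamma[u(t)]$.
  As long as $u_\varepsilon$ exists and $t\le T$, define $z$ through $u_\varepsilon=u+a(W+z)$.
  Since $a'=\sigma a$, we have
  \begin{equation*}
    z_t=(\Lcal_u-\sigma)z+(\Lcal_u-\sigma)W+aB(W+z,W+z), \qquad z(0)=0.
  \end{equation*}
  We let the radius decrease according to $\rho=2-t/T$.
  For fixed $J$, the norms $\norm{\cdot}_\rho$ and $[\cdot]_\rho$ are equivalent to the $H^3$ norm, so $\norm{z}_\rho^2$ is continuously differentiable, with
  \begin{equation*}
    \frac12\frac{\dee}{\dee t}\norm{z}_\rho^2+\frac1T[z]_\rho^2=(z_t,z)_\rho.
  \end{equation*}
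  As $4/L\le\e^{-\ell}$, Lemma~\ref{lem:lin} applies with $K\le\e^\ell$.
  Together with Lemma~\ref{lem:nonlin} and \eqref{eq:embed}, it shows that, as long as $\norm{z}_\rho\le1$,
  \begin{equation*}
    \frac12\frac{\dee}{\dee t}\norm{z}_\rho^2+\frac1T[z]_\rho^2\le(\gamma-\sigma)\norm{z}_\rho^2+C\e^\ell L^{-1}+C\e^{2\ell}L^{-1/2}\left(1+[z]_\rho^2\right).
  \end{equation*}
  We have $C\e^{2\ell}L^{-1/2}\le\e^{-\ell}\le1/T$, so the term with $[z]_\rho^2$ on the right can be absorbed.
  Gronwall's inequality and \eqref{eq:hyp} now yield
  \begin{equation}\label{eq:z}
    \norm{z}_\rho^2\le CT\e^{2\ell}L^{-1/2}\exp\bigl(2\Gamma(u,T)-2\Sigma_\tau(u,T)\bigr)\le C\e^{5\ell}L^{-1/2}\le L^{-1/3}.
  \end{equation}
  By continuity, $\norm{z}_\rho$ never reaches one, and \eqref{eq:z} holds for as long as $z$ is defined.
  In particular $\norm{u_\varepsilon}_\Acal$ stays bounded, and by Proposition~\ref{prp:local}(ii) the solution $u_\varepsilon$ exists on all of $[0,T]$.

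  According to \eqref{eq:embed} and \eqref{eq:z}, the two norms in \eqref{eq:close} are at most $C\e^{2\ell}L^{-1/6}$ and $C\e^{2\ell}L^{-5/2}$, respectively, which proves \eqref{eq:close}.
  The estimates \eqref{eq:new} follow from \eqref{eq:strain}, \eqref{eq:Wprop}, and \eqref{eq:close}, because the errors add up to at most $T(\e^{-3\ell}+C\e^{2\ell}L^{-3})\le1$.

  Finally, we apply the first estimate in \eqref{eq:embed} to $u_\varepsilon-u$ and let $J\to\infty$. Since $\jb{k}\ge\abs{k}/L^4$, we get
  \begin{equation*}
    \sum_k\abs{k}\e^{\abs{k}/L^4}\abs{\hat u_\varepsilon(t,k)-\hat u(t,k)}\le C\e^{2\ell}.
  \end{equation*}
  Using $\abs{k}\le2L^4\e^{\abs{k}/(2L^4)}$ and $\e^{-\ell^4}\le1/(2L^4)$, we arrive at
  \begin{equation*}
    \sum_k\abs{k}^2\exp\bigl(\e^{-\ell^4}\abs{k}\bigr)\abs{\hat u_\varepsilon(t,k)}\le\e^\ell+CL^4\e^{2\ell}\le\e^{\ell^4},
  \end{equation*}
  so $u_\varepsilon$ has level $\ell^4$.
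\end{proof}

\begin{rem}
  Proposition~\ref{prp:layer} places no restriction on the size of $\Gamma(u,T)$ itself, beyond the level, and no lower bound on $\abs{\varepsilon}$.
  This allows us to start from an amplitude which is smaller than any fixed power of $1/L$, and is the reason why our initial data will be smooth.
\end{rem}

\section{Blow-up close to steady flows}\label{s:steady}
The singularities which we construct resemble breaking waves, in that the velocity stays continuous while its gradient becomes infinite.

\begin{dfn}
  A smooth solution $u$ \emph{breaks at} $x_0\in\T^2$ if its lifespan $T^*$ is finite,
  \begin{equation*}
    \sup_{t<T^*}\norm{u(t)}_{W^{1,r}}<\infty \quad\text{for all } r<\infty, \qquad\text{and}\qquad \liminf_{t\to T^*}\,(T^*-t)\curl u(t,x_0)>0.
  \end{equation*}
\end{dfn}

Steady solutions of \eqref{eq:ML} are easy to find.
Every shear flow $U=(\phi(x_2),0)$ is one.
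So is every field $U$ with $-\Delta U=\lambda U$, such as the Taylor--Green vortex, since then $v$ is a multiple of $U$ and $(U\cdot\nabla)U$ is a gradient.

\begin{thm}\label{thm:steady}
  Let $\alpha>0$, and let $U$ be a real analytic steady solution of \eqref{eq:ML} on $\T^2$ with zero mean.
  Then every $C^\infty$ neighborhood of $U$ contains a field whose solution breaks.
  In particular, \eqref{eq:ML} has smooth solutions with finite lifespan both on $\T^2$ and on $\T^3$.
\end{thm}

For the proof we single out a property of solutions which reproduces itself when a layer is added.

\begin{dfn}
  A solution $u$ on $[0,T]$ is \emph{$\ell$-amplifying} if it has level $\ell$ and there is a unit vector $\tau$ such that
  \begin{equation}\label{eq:ampl}
    \Sigma_\tau(u,T)\ge2\ell^3 \qquad\text{and}\qquad \Gamma(u,T)-\Sigma_\tau(u,T)\le\ell.
  \end{equation}
\end{dfn}

\begin{lem}\label{lem:repro}
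  In the setting of Proposition~\ref{prp:layer}, assume in addition that $\varepsilon>0$, $\Gamma(u,T)\le2\ell^3$, and $I(T)\ge5\ell^{12}$.
  Then $u_\varepsilon$ is $\ell^4$-amplifying on $[0,T]$.
\end{lem}

\begin{proof}
  We know that $u_\varepsilon$ has level $\ell^4$, and \eqref{eq:new} gives
  \begin{gather*}
    \Sigma_{\tau'}(u_\varepsilon,T)\ge\tfrac12I(T)-\Gamma(u,T)-1\ge2\ell^{12},\\
    \Gamma(u_\varepsilon,T)-\Sigma_{\tau'}(u_\varepsilon,T)\le2\Gamma(u,T)+2\le\ell^4. \qedhere
  \end{gather*}
\end{proof}

\begin{prp}\label{prp:cascade}
  Let $u$ be $\ell$-amplifying on $[0,T]$, where $\ell\ge\ell_0$, and set $\ell_j=\ell^{4^{j-1}}$ for $j\ge1$.
  Then there is a field $w$ with
  \begin{equation}\label{eq:w}
    \sum_k\abs{k}^{s+1}\abs{\hat w(k)}\le3^s\sum_{j=1}^\infty\exp\bigl(4s\ell_j^2-\ell_j^3\bigr) \quad\text{for all } s\ge0,
  \end{equation}
  such that the solution with initial datum $u(0)+w$ breaks at the origin at a time $T^*\le T$.
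\end{prp}

Observe that, for each $s$, the right-hand side of \eqref{eq:w} is finite and tends to zero as $\ell\to\infty$.

\begin{proof}
  Starting from $u_1=u$ and $T_1=T$, we construct solutions $u_j$ which are $\ell_j$-amplifying on $[0,T_j]$.
  Given $u_j$, with direction $\tau_j$ as in \eqref{eq:ampl}, let
  \begin{equation*}
    \varepsilon_j=\e^{-\ell_j^3}, \qquad a_j(t)=\varepsilon_j\exp\Sigma_{\tau_j}(u_j,t).
  \end{equation*}
  Since $a_j(0)<1$ and $a_j(T_j)\ge\e^{\ell_j^3}$, there is a first time $T_{j+1}\in(0,T_j)$ at which $a_j=\e^{2\ell_j}$.
  The hypotheses of Proposition~\ref{prp:layer} hold on $[0,T_{j+1}]$.
  We denote the resulting layer by $W_j$ and the resulting solution by $u_{j+1}$, so that $u_{j+1}(0)=u_j(0)+\varepsilon_jW_j$.
  The choice of $T_{j+1}$ means that $\Sigma_{\tau_j}(u_j,T_{j+1})=\ell_j^3+2\ell_j$, whence
  \begin{equation*}
    \Gamma(u_j,T_{j+1})\le\ell_j^3+3\ell_j\le2\ell_j^3.
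  \end{equation*}
  Moreover, $a_j'\le\gamma[u_j]a_j\le\e^{\ell_j}a_j$, and therefore
  \begin{equation*}
    \int_0^{T_{j+1}}a_j\dee t\ge\e^{-\ell_j}\bigl(\e^{2\ell_j}-1\bigr)\ge5\ell_j^{12}.
  \end{equation*}
  By Lemma~\ref{lem:repro}, $u_{j+1}$ is $\ell_{j+1}$-amplifying on $[0,T_{j+1}]$, which closes the induction.

  Now let $w=\sum_j\varepsilon_jW_j$.
  As $\norm{W_j}_\Acal=1$ and the frequencies of $W_j$ have length at most $3\e^{4\ell_j^2}$, we obtain \eqref{eq:w}.
  In particular $w$ is smooth, and $u_j(0)\to u(0)+w$ in $C^\infty$.
  Let $u_\infty$ be the solution with this initial datum, and let $T^*$ be its lifespan.

  We claim that $T^*\le T_i$ for every $i$.
  Otherwise, Proposition~\ref{prp:local}(i) shows that the $u_j$ converge in $C([0,T_i];H^3)$.
  This is impossible, since for all $j\ge i$ we have $T_{j+1}<T_i$ and, by \eqref{eq:close},
  \begin{equation*}
    \norm{u_{j+1}(T_{j+1})-u_j(T_{j+1})}_\Acal\ge\e^{2\ell_j}-1.
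  \end{equation*}

  It remains to describe the singularity.
  For $t<T^*$ all the estimates \eqref{eq:close} are available, and $u_j(t)\to u_\infty(t)$ in $H^3$. Hence
  \begin{equation*}
    u_\infty(t)=u(t)+\sum_{j=1}^\infty\bigl(a_j(t)W_j+R_j(t)\bigr), \qquad\text{where}\quad \sum_{j=1}^\infty\norm{R_j(t)}_\Acal\le1.
  \end{equation*}
  Let $M=1+\max_{[0,T]}\norm{u}_\Acal$. All $a_j$ are positive, so \eqref{eq:Wprop} and Proposition~\ref{prp:local}(ii) imply that
  \begin{equation*}
    \curl u_\infty(t,0)\ge\sum_{j=1}^\infty a_j(t)-M\ge\norm{u_\infty(t)}_\Acal-2M\ge\frac{c}{T^*-t}-2M.
  \end{equation*}
  Finally, for $2\le r<\infty$, interpolation between $L^2$ and $L^\infty$ and \eqref{eq:close} give
  \begin{equation*}
    \norm{\nabla(u_{j+1}-u_j)(t)}_{L^r}\le2\exp\bigl(2\ell_j-4\ell_j^2/r\bigr).
  \end{equation*}
  The right-hand side is summable and independent of $t$, so $u_\infty$ stays bounded in $W^{1,r}$.
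\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steady}]
  The zero solution is a $C^\infty$ limit of nonzero analytic shear flows, so we may assume that $U\neq0$.
  Then $\gamma[U]>0$, because $\Delta U=2\nabla\cdot S[U]$.
  After a translation, the maximum defining $\gamma[U]$ is attained at the origin.
  The traceless matrix $S[U](0)$ then has the eigenvalues $\pm\gamma[U]$, and hence there is a unit vector $\tau$ with $\sigma_\tau[U]=\gamma[U]$.
  Consequently \eqref{eq:ampl} holds for $T=2\ell^3/\gamma[U]$.
  As $U$ is analytic, it has level $\ell$ on $[0,T]$ for all sufficiently large $\ell$.
  The first claim follows by applying Proposition~\ref{prp:cascade} and letting $\ell\to\infty$, and the claim on $\T^3$ follows from Remark~\ref{rem:3d}.
\end{proof}

\section{Blow-up close to arbitrary flows}\label{s:dense}
We now drop the assumption that the background is steady.
For a general solution we have no information on the strain, so there is no reason for it to be amplifying.
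We will see, however, that finitely many preliminary layers with suitably chosen signs always make it so.
These layers are small in $\norm{\cdot}_\Acal$, and hence in $C^1$, but not in higher norms.

\begin{thm}\label{thm:dense}
  Let $\alpha>0$ and $\delta>0$, and let $u_0$ be any field on $\T^2$.
  Then there is a field $\tilde u_0$ with $\norm{\tilde u_0-u_0}_\Acal\le\delta$ whose solution has lifespan at most $64/\delta$.
  If the lifespan of the solution with datum $u_0$ exceeds $64/\delta$, then $\tilde u_0$ can be chosen such that its solution breaks at any prescribed point.
\end{thm}

In particular, the smooth data which lead to blow-up are dense, with respect to the $C^1$ norm, among all divergence-free $C^1$ vector fields on $\T^2$ with zero mean.

\begin{proof}
  Let $T=64/\delta$, and translate the prescribed point to the origin.
  Truncating the Fourier series of $u_0$, we obtain a trigonometric polynomial whose distance from $u_0$ in $\norm{\cdot}_\Acal$ is at most $\delta/4$. Let $u_1$ be its solution.
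  If the solution with datum $u_0$ exists beyond $T$, then by Proposition~\ref{prp:local}(i) we can arrange that $u_1$ does so too.
  Otherwise only the first claim is to be shown, and it is immediate if $u_1$ has lifespan at most $T$.
  We may thus assume that $u_1$ is smooth on $[0,T]$.

  By Proposition~\ref{prp:local}(iii), we can choose $\lambda_1\ge\ell_0$ such that $u_1$ has level $\lambda_1$ on $[0,T]$ and $\Gamma(u_1,T)\le\lambda_1/2$.
  We also require that $\delta\le\e^{\lambda_1}$, and that the right-hand side of \eqref{eq:w} with $s=0$ is at most $\delta/4$ whenever $\ell\ge\lambda_1$.
  By Proposition~\ref{prp:cascade}, it is then enough to find a solution which is $\ell$-amplifying on $[0,T]$ for some $\ell\ge\lambda_1$, and whose initial datum is within $\delta/2$ of $u_1(0)$.
  Assume, for a contradiction, that there is no such solution.

  For $j\ge1$ we introduce
  \begin{equation*}
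    \lambda_{j+1}=\lambda_j^{13}, \qquad \varepsilon_j=2^{-j-1}\delta, \qquad E_j=\bigl[(1-2^{1-j})T,\,(1-2^{-j})T\bigr],
  \end{equation*}
  together with the numbers
  \begin{equation}\label{eq:kappa}
    \kappa_1=0, \qquad \kappa_{j+1}=4^{2-j}\e^{\kappa_j}-1.
  \end{equation}
  We will construct solutions $u_j$ on $[0,T]$ of level $\lambda_j$, and unit vectors $\tau_j$, such that
  \begin{equation}\label{eq:ind}
    \norm{u_j(0)-u_1(0)}_\Acal\le\sum_{i<j}\varepsilon_i, \qquad \Gamma(u_j,T)\le\frac{\lambda_j}{2}, \qquad \frac{1}{\abs{E_j}}\int_{E_j}\Sigma_{\tau_j}(u_j,t)\dee t\ge\kappa_j.
  \end{equation}
  For $j=1$, the last condition holds for one of the two coordinate directions, since $\Sigma_{\tau^\perp}=-\Sigma_\tau$.

  Given $u_j$ and $\tau=\tau_j$, we apply Proposition~\ref{prp:layer} with $\ell=\lambda_j$, once for $\varepsilon=\varepsilon_j$ and once for $\varepsilon=-\varepsilon_j$.
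  The assumptions \eqref{eq:hyp} are met, as $\Gamma-\Sigma_\tau\le2\Gamma\le\lambda_j$ and $\abs{a}\le\delta\e^{\lambda_j/2}\le\e^{2\lambda_j}$.
  We obtain two solutions $u^+$ and $u^-$ of level $\lambda_j^4$, which share the same function $I$.
  Their initial data are within $\sum_{i\le j}\varepsilon_i<\delta/2$ of $u_1(0)$.
  By our assumption, $u^+$ is not $\lambda_j^4$-amplifying, so Lemma~\ref{lem:repro} forces $I(T)<5\lambda_j^{12}$.
  It then follows from \eqref{eq:new:Gamma} that
  \begin{equation*}
    \Gamma(u^\pm,T)\le\frac{\lambda_j}{2}+\frac52\lambda_j^{12}+1\le\frac{\lambda_{j+1}}{2}.
  \end{equation*}
  For $t\in E_{j+1}$, Jensen's inequality and \eqref{eq:ind} give
  \begin{equation*}
    I(t)\ge\varepsilon_j\int_{E_j}\exp\Sigma_\tau(u_j,t')\dee t'\ge\varepsilon_j2^{-j}T\e^{\kappa_j}=2\kappa_{j+1}+2.
  \end{equation*}
  When we subtract the estimates \eqref{eq:new:Sigma} for the two signs, the unknown contribution of $u_j$ cancels, and we are left with
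  \begin{equation*}
    \Sigma_{\tau'}(u^+,t)+\Sigma_{(\tau')^\perp}(u^-,t)=\Sigma_{\tau'}(u^+,t)-\Sigma_{\tau'}(u^-,t)\ge I(t)-2\ge2\kappa_{j+1}
  \end{equation*}
  on $E_{j+1}$.
  At least one of the two terms on the left therefore has mean value at least $\kappa_{j+1}$ over $E_{j+1}$.
  Accordingly, we let $(u_{j+1},\tau_{j+1})$ be either $(u^+,\tau')$ or $(u^-,(\tau')^\perp)$, and \eqref{eq:ind} holds for $j+1$.

  Since $\Sigma_\tau\le\Gamma$, we conclude from \eqref{eq:ind} that
  \begin{equation}\label{eq:contra}
    \kappa_j\le\lambda_j=\lambda_1^{13^{j-1}} \quad\text{for all } j\ge1.
  \end{equation}
  On the other hand, \eqref{eq:kappa} gives $\kappa_2=3$ and $\kappa_3=\e^3-1>12$.
  Whenever $\kappa_j\ge4j$ and $j\ge3$, we have $4^{2-j}\e^{\kappa_j/2}\ge2$, and thus $\kappa_{j+1}\ge\e^{\kappa_j/2}\ge\e^{2j}\ge4(j+1)$.
  By induction these inequalities hold for all $j\ge3$, so that
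  \begin{equation*}
    \kappa_{j+3}\ge\exp\left(\tfrac12\exp\left(\tfrac12\e^{2j}\right)\right).
  \end{equation*}
  For large $j$ this contradicts \eqref{eq:contra}.
\end{proof}

\begin{rem}
  The bound $64/\delta$ depends neither on $u_0$ nor on $\alpha$, and its order in $\delta$ is optimal.
  Indeed, for $u_0=0$, Proposition~\ref{prp:local}(ii) shows that every field with $\norm{\tilde u_0}_\Acal\le\delta$ has lifespan at least $c/\delta$.
\end{rem}

Our arguments do not decide whether the blow-up is stable under perturbations, or whether the data which produce it are dense in $C^\infty$.
Moreover, the three-dimensional examples are independent of one variable, and density is only shown on $\T^2$, where Proposition~\ref{prp:sharp} is available.

\end{document}
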